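\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bg}{\overline{\mathfrak{g}}}
\newcommand{\ol}{\overline}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\cd}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
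\DeclareMathOperator{\SO}{SO}

\title{Positive frames and the Calegari--Emerton conjectures for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Calegari--Emerton conjecture on completed homology, with $p$ inverted, for all arithmetic real hyperbolic manifolds of dimension at least four which are not of triality type. We also prove it for irreducible lattices in $\SO(2m,1)\times \SO(2m,1)$, $m\geq 2$, a non-Hermitian family of real rank two. The codimension of completed homology is shown to grow quadratically with the distance from the middle degree, where the conjecture asks for linear growth. The proof is an induction on characteristic varieties of Iwasawa modules. It rests on a connectivity theorem for positive frames which is valid in every signature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

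\subsection{Completed cohomology without Shimura varieties}

Fix a prime $p$. Let $G/\Q$ be a semisimple group, let $X=G(\R)/K_\infty$ be its symmetric space, and put $D=\dim X$. For a tame level $K^p$, Emerton's completed homology and cohomology are
\[
\tH_i=\varprojlim_{K} H_i(X_{K^pK},\Zp),\qquad
\tH^i=\varprojlim_r\varinjlim_{K} H^i(X_{K^pK},\Z/p^r).
\]
Here $K$ runs over the compact open subgroups of $G(\Qp)$, and $X_{K^pK}$ is the locally symmetric space of that level. There are variants $\tH_i^{BM}$ and $\tH^i_c$. These groups play the role of $p$-adic automorphic forms on $G$.

The homology groups are finitely generated over $\Zp[[K]]$, so their size can be measured by a codimension. Calegari and Emerton \cite{ce} predicted these codimensions for every $G$. Most of the evidence comes from the $p$-adic geometry of Shimura varieties, and so requires $X$ to be Hermitian. In this paper we treat groups for which no such geometry is available.

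\subsection{Main results}

Put $l_0=\operatorname{rank}G(\R)-\operatorname{rank}K_\infty$ and $q_0=(D-l_0)/2$. We use the conjecture in the form given by Hansen and Johansson \cite[Conjecture 1.3]{hj}.

\begin{conj}[Calegari--Emerton]\label{conj}
For every $K^p$ and for $?\in\{\emptyset,BM\}$:
\begin{enumerate}
\item $\tH^i$ and $\tH^i_c$ vanish if $i>q_0$;
\item $\tH_i^?$ vanishes if $i>q_0$, and $\tH_{q_0}^?$ has no $p$-torsion;
\item $\cd\tH_i^?\geq q_0+l_0-i$ if $i<q_0$;
\item $\cd\tH_{q_0}^?=l_0$.
\end{enumerate}
\end{conj}

The original \cite[Conjecture 1.5]{ce} asks for strict inequality in (3). We say that the conjecture holds \emph{rationally} if (1)--(4) hold after inverting $p$, with codimension measured over $\Zp[[K]][1/p]$.

The earlier results are as follows.
\begin{itemize}
\item Calegari and Emerton computed the ranks of the $\tH_i$ in \cite{ce-annals}, which gives (4) when $l_0=0$. For hyperbolic $3$-manifolds the rational conjecture follows from this and duality; see \cite{ce,ce-3}.
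\item Scholze \cite{scho} proved the vanishing of $\tH^i_c$ for Shimura varieties of Hodge type. Hansen and Johansson \cite[Theorem 1.4]{hj} proved the whole of Conjecture \ref{conj} for connected Shimura data of pre-abelian type.
\item For arbitrary Shimura varieties, vanishing above the middle degree is due to Rodr\'iguez Camargo \cite{rc} rationally and to He \cite{he} integrally.
\item Below the middle degree, Lan and Pan \cite{lp} restrict the infinitesimal characters that occur for Shimura varieties. Pan \cite{pan} obtains rational codimension at least $3(q_0-i)$ for Hilbert modular varieties.
\end{itemize}

Write $\HH^n$ for real hyperbolic $n$-space. Our main result is the following.

\begin{theo}\label{main}
Let $G$ be $\Q$-simple and let $n\geq4$. Suppose that either
\begin{itemize}
\item[(a)] $X=\HH^n$, and $G$ is not of triality type (which is automatic if $n\neq7$); or
\item[(b)] $X=\HH^n\times\HH^n$, and $n$ is even.
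\end{itemize}
Then Conjecture \ref{conj} holds rationally for $G$, for every prime $p$. The rational inequalities in (3) are strict, except possibly for $i=q_0-1$ in case (b).
\end{theo}

None of these spaces is Hermitian. Case (a) has $l_0=1$ when $n$ is odd. It includes the manifolds defined by skew-Hermitian forms over quaternion algebras, which contain no closed totally geodesic hypersurface. Case (b) has real rank two.

Theorem \ref{main} follows from a bound valid for orthogonal groups of any signature. Let $V$ be either a quadratic space over a totally real field, in which case we put $e=1$, or a skew-Hermitian space over a totally indefinite quaternion division algebra over such a field, in which case we put $e=2$. The associated group $G_V/\Q$ has real points $\prod_\tau\SO(a_\tau,b_\tau)$; see \S\ref{orth}. Put $a=\min_\tau\lfloor a_\tau/e\rfloor$ and
\[
\beta(t)=\max\Big\{(e+1)t+1,\ \Big(1-\frac1p\Big)^2\binom{t+2}{2}\Big\}.
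\]

\begin{theo}\label{bounds}
Suppose that $G=G_V$ is semisimple and $D>0$. For $i\geq0$ put
\[
t=\begin{cases}
n-2i-1&\text{if }\sum b_\tau=1\ (\text{so }X=\HH^n)\text{ and }e=1,\\
(n-2i-1)/2&\text{if }\sum b_\tau=1\ (\text{so }X=\HH^n)\text{ and }e=2,\\
a-i-1&\text{if }\sum b_\tau\geq2.
\end{cases}
\]
\begin{enumerate}
\item If $t\geq0$, then $\cd\tH_i[1/p]\geq\beta(t)$.
\item If $\sum b_\tau\geq2$, then $\tH_c^j[1/p]=0$ for $j>D-a$.
\item Suppose that $e=1$, that one signature is $(n,2)$, and that all other $b_\tau$ vanish. Then the bound in (1) also holds with coefficients in $\Zp$ and in $\Fp$.
\end{enumerate}
\end{theo}

Part (3) concerns orthogonal Shimura varieties. In degree $q_0-j$ it replaces the bound $j$ of \cite{hj} by $\max\{2j-1,(1-1/p)^2\binom{j+1}2\}$.

We do not prove the integral conjecture for the groups of Theorem \ref{main}. Theorem \ref{integral} reduces it to sublinear growth of mod $p$ Betti numbers below the middle degree, which is itself predicted by the conjecture.

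\subsection{Step One: positive frames}

The topological input is a Lefschetz theorem. Consider the frames in $V$ which span a totally positive subspace and whose vectors all lie in one prescribed residue class modulo $p$. They form a simplicial complex, and we prove that its reduced homology vanishes up to degree $a-2$. Hence, in degrees below $a$ and with any coefficients, the homology of an arithmetic group is assembled from that of smaller orthogonal groups. The freedom to prescribe the residue class is essential for the next step.

Lefschetz properties of arithmetic hyperbolic manifolds were studied by Bergeron--Clozel \cite{bc} and, topologically, by Bergeron--Haglund--Wise \cite{bhw}. Inductions over hypersurfaces are used for $L^2$-homology in \cite{os}. Frame complexes and their spectral sequences come from homological stability, as in \cite{vo}.

\subsection{Step Two: characteristic varieties}

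An Iwasawa module has a characteristic variety in the dual of the mod $p$ Lie algebra. By the vanishing of $L^2$-Betti numbers, rational completed homology below the middle degree is torsion, so its characteristic variety satisfies one nontrivial equation. Step One transports such equations from subgroups to $G$. The outcome is that, for any $t$ vectors modulo $p$, there is an equation involving only elements of the Lie algebra that kill those vectors. Differentiating turns this into a problem of linear algebra, whose solution gives $\beta(t)$.

\medskip

Section \ref{prelim} contains preliminaries. Section \ref{sec:ind} carries out Step Two, and Section \ref{sec:main} proves the theorems above. Step One occupies Section \ref{sec:frames}, which uses only the notation of \S\ref{orth}.

\section{Preliminaries}\label{prelim}

Throughout, $k$ is $\Fp$ or $\Qp$. For a compact $p$-adic Lie group $K$ we write $\Qp[[K]]=\Zp[[K]][1/p]$.

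\subsection{Characteristic ideals}

The ring $\La=k[[K]]$ is noetherian. The codimension of a finitely generated $\La$-module $M$ is
\[
\cd M=\inf\{r:\Ext^r_\La(M,\La)\neq0\},
\]
so that $\cd 0=\infty$. It is unchanged by restriction to an open subgroup. If $K$ is pro-$p$ and $K'\sub K$ is closed, then $\La$ is faithfully flat over $k[[K']]$ on both sides, by \cite[Lemma 4.5]{brumer}. So codimension is also unchanged by induction from $K'$. The trivial module $k$ has codimension $\dim K$. See \cite{ab} for background.

Now let $K=\exp\g_0$, where $\g_0$ is a $\Zp$-Lie lattice with $[\g_0,\g_0]\sub p^2\g_0$. Then $K$ is uniform and $\La$ is a domain. A module has positive codimension if and only if it is torsion. Put $\bg=\g_0/p\g_0$. For the filtration by powers of the maximal ideal, sending $\xi$ to the symbol of $\exp(\xi)-1$ gives an isomorphism
\[
\Sym\bg\cong\gr\Fp[[K]]
\]
by \cite[Theorem 7.24]{ddms}.

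For $k=\Fp$, let $I(M)\sub\Sym\bg$ be the radical of the annihilator of $\gr M$, for any good filtration on $M$. For $k=\Qp$, choose a finitely generated $\Zp[[K]]$-submodule $M_0$ spanning $M$, and put $I(M)=I(M_0/pM_0)$. This double reduction is the one used by Ardakov and Wadsley \cite[\S3]{aw}.

\begin{lemm}\label{char}
The ideal $I(M)$ is well defined and has the following properties.
\begin{enumerate}
\item If $0\to M'\to M\to M''\to0$ is exact, then $I(M)=I(M')\cap I(M'')$.
\item $\cd M$ is at least the height of $I(M)$.
\item If $M$ is torsion, then $I(M)\neq0$.
\item Let $\g_0'\sub\g_0$ be a saturated Lie sublattice, let $\La'=k[[\exp\g_0']]$, and let $M$ be a finitely generated $\La'$-module. Then $I(M)\sub I(\La\otimes_{\La'}M)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $k=\Fp$. Well-definedness, (1) and (2) are standard facts about complete filtered rings with regular commutative graded ring; see \cite[\S5]{ab}. A torsion module is a quotient of a finite sum of modules $\La/\La\lambda$ with $\lambda\neq0$, and the symbol of $\lambda$ lies in $I(\La/\La\lambda)$. This gives (3). For (4), the graded module of $\La\otimes_{\La'}M$ for the tensor filtration is a quotient of $\gr\La\otimes_{\gr\La'}\gr M$.

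Let $k=\Qp$. If $pM_0\sub M_1\sub M_0$, then $M_0/p$ and $M_1/p$ both have two-step filtrations with pieces $M_0/M_1$ and $M_1/pM_0$. Any two lattices are joined by a chain of such pairs, so $I(M)$ is well defined. A lattice in $M$ induces lattices in $M'$ and $M''$, and their reductions form a short exact sequence. This gives (1). For (2), the module $\Ext^r(M_0,\Zp[[K]])/p$ injects into $\Ext^r_{\Fp[[K]]}(M_0/p,\Fp[[K]])$, and we apply Nakayama's lemma. If $M$ is torsion, each element of $M_0$ is killed by an element of $\Zp[[K]]$ not divisible by $p$. Thus $M_0/p$ is torsion, which gives (3). Finally, induction takes lattices to lattices by flatness, which gives (4).
\end{proof}

\subsection{Completed homology of arithmetic groups}\label{comp}

All arithmetic groups $\G\sub G(\Q)$ will be assumed to be neat, to lie in $G(\R)^+$, and to lie in a pro-$p$ compact open subgroup $K\sub G(\Qp)$. Let $\G$ act on $\La=k[[K]]$ by right multiplication, and put
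\[
H_i(\G)=H_i(\G\backslash\ol X,\La),\qquad H_i^{BM}(\G)=H_i(\G\backslash\ol X,\G\backslash\partial\ol X;\La),
\]
where $\ol X$ is the Borel--Serre bordification. These are finitely generated left $\La$-modules, and the first is the group homology $H_i(\G,\La)$. We use the following standard facts; compare \cite[\S\S3.2, 3.4]{hj}.
\begin{itemize}
\item The modules $H_i^?(\G)$ are induced from the closure of $\G$ in $K$. By this and Shapiro's lemma, their codimensions do not depend on $K$. They do not change if $\G$ is intersected with an open subgroup of $K$.
\item For small $K$, the adelic completed homology with coefficients in $k$ is a finite direct sum of such modules, one for each component of $X_{K^pK}$, up to conjugating $K$. The same holds for Borel--Moore homology.
\item The group $\tH^i[1/p]$ is the continuous dual of $\tH_i[1/p]$, and $\tH^i_c[1/p]$ is that of $\tH_i^{BM}[1/p]$. The same duality holds with coefficients in $\Fp$. See \cite[Theorem 1.1 and \S1.7]{ce}.
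\item Poincar\'e duality gives spectral sequences \cite[\S1.3]{ce}
\begin{equation}\label{pd}
\begin{aligned}
E_2^{rs}=\Ext^r_\La(H_s(\G),\La)&\Rightarrow H^{BM}_{D-r-s}(\G),\\
E_2^{rs}=\Ext^r_\La(H_s^{BM}(\G),\La)&\Rightarrow H_{D-r-s}(\G).
\end{aligned}
\end{equation}
In particular $H_i(\G)$ and $H^{BM}_{D-i}(\G)$ have the same rank.
\end{itemize}

Our only analytic input is the following known result.

\begin{theo}\label{l2}
Let $G$ be semisimple and $k=\Qp$. Then $H_i(\G)$ has codimension zero if and only if $l_0=0$ and $2i=D$.
\end{theo}

This goes back to \cite{ce-annals}. For an arbitrary arithmetic $\G$, the rank of $H_i(\G)$ is the $i$-th $L^2$-Betti number of $\G$ by \cite[\S2]{blls}. These numbers are nonzero exactly in the stated case, by Borel's computation \cite[Theorem 5.12]{lueck} and, for non-uniform lattices, Gaboriau's proportionality theorem \cite{ga}.

\subsection{Orthogonal groups}\label{orth}

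Let $F$ be a totally real field. Let $(V,\langle\,,\rangle)$ be a nondegenerate space of one of two kinds:
\begin{itemize}
\item a quadratic space over $B=F$, with $e=1$;
\item a skew-Hermitian right vector space over a quaternion division algebra $B/F$ split at all real places, with $e=2$.
\end{itemize}
Let $G_V$ be the restriction of scalars to $\Q$ of the identity component of the isometry group.

For each real place $\tau$, Morita equivalence gives a real quadratic space $V_\tau$ and an identification $V\otimes_{F,\tau}\R=V_\tau^e$. When $e=2$, the form becomes the $2\times2$ matrix of inner products, multiplied by a fixed invertible alternating matrix. We may change the sign of the form on each $V_\tau$, and we fix these signs once and for all. Let $(a_\tau,b_\tau)$ be the signature of $V_\tau$. Then $G_V(\R)=\prod_\tau\SO(a_\tau,b_\tau)$. Put
\[
V_\infty=V\otimes_\Q\R=\prod_\tau V_\tau^e,\qquad
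a=\min_\tau\lfloor a_\tau/e\rfloor,\qquad c=e\sum_\tau b_\tau,\qquad D=\sum_\tau a_\tau b_\tau .
\]
We assume $c\geq1$. When $G_V$ is semisimple, $D=\dim X$ as before.

A finite family $(v_j)_{j\in J}$ in $V_\infty$ gives $e|J|$ vectors in each $V_\tau$. We call it a \emph{positive frame} if the Gram matrix of these vectors is positive definite for every $\tau$. This is an open condition. A $B$-subspace $U\sub V$ is \emph{positive} if it has a basis which is a positive frame. In that case $V=U\oplus U^\perp$, and the pointwise stabilizer of $U$ in $G_V$ is $G_{U^\perp}$. If $\dim_BU=m$, the invariants $(a,c,D)$ of $U^\perp$ are
\begin{equation}\label{inv}
(a-m,\ c,\ D-cm).
\end{equation}

\begin{defi}\label{delta}
For $\Phi\sub V_\infty$, let $\Delta(\Phi)$ be the simplicial complex whose simplices are the positive frames $(v_j)_{j\in J}$ with $J\sub\{1,\dots,a\}$ and all $v_j\in\Phi$. Faces are obtained by shrinking $J$. Thus a vertex is a pair $(j,v)$.
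\end{defi}

We prove in Theorem \ref{conn} that, if $\Phi$ is dense, the reduced homology of $\Delta(\Phi)$ vanishes in degrees $\leq a-2$.

\section{Completed homology of orthogonal groups}\label{sec:ind}

In this section $G=G_V$.

\subsection{The torsion hypothesis}

For a positive subspace $U$, put $\G_U=\G\cap G_{U^\perp}(\Q)$. This is an arithmetic subgroup of $G_{U^\perp}$ satisfying the conventions of \S\ref{comp}.

\begin{defi}
The group $\G$ \emph{satisfies (S) over $k$} if the following holds. For every positive $U\sub V$, including $U=0$, such that $U^\perp$ is not a split quadratic plane over $\Q$, the module $H_i(\G_U)$ has positive codimension whenever $2i<D(U^\perp)$.
\end{defi}

If $\G$ satisfies (S), then so does each $\G_U$.

\begin{prop}\label{S}
Condition (S) always holds over $\Qp$. It holds over $\Fp$ if $e=1$, one signature is $(n,2)$, and all other $b_\tau$ vanish.
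\end{prop}

\begin{proof}
We may assume $D(U^\perp)>0$. Suppose first that $G_{U^\perp}$ is a torus. If it is anisotropic, then $\G_U$ is cocompact in a noncompact group, hence infinite. Otherwise it is $\mathrm{Res}_{F/\Q}\mathbb{G}_m$ with $F\neq\Q$, and $\G_U$ is again infinite. In both cases the homology is killed by $\gamma-1$ for any $1\neq\gamma\in\G_U$, so it is torsion.

Otherwise $G_{U^\perp}$ is semisimple. Over $\Qp$ we apply Theorem \ref{l2}. In the case stated over $\Fp$, the group $G_{U^\perp}$ has a connected Shimura datum of abelian type, of complex dimension $d=D(U^\perp)/2$. By \cite[Theorem 4.4]{hj}, which allows arbitrary arithmetic groups, $H_j^{BM}(\G_U)=0$ for $j>d$. By \eqref{pd}, $H_i(\G_U)$ has rank zero for $i<d$.
\end{proof}

\subsection{Equations for the characteristic variety}

Write $V_p=V\otimes\Qp$ and $B_p=B\otimes\Qp$, and let $\g$ be the Lie algebra of $G(\Qp)$. We shall regard elements of $\g$ as forms on $V_p$.

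If $e=1$, put $E=F\otimes\Qp$. If $e=2$, let $E=\prod_{v\mid p}E_v$, where $E_v$ is the unramified quadratic field extension of $F_v$, and fix an embedding $E\sub B_p$. The involution of $B_p$ induces the nontrivial automorphism of each $E_v$. In both cases let $\mathrm{pr}\colon B_p\to E$ be the projection of $E$-bimodules. For $\xi\in\g$ define
\[
\xi(x,y)=\mathrm{pr}\langle x,\xi y\rangle\in E\qquad(x,y\in V_p).
\]
This form determines $\xi$. It satisfies $\xi(xu,yw)=\ol u\,\xi(x,y)\,w$ for $u,w\in E$, and it is alternating if $e=1$.

For an $\mathcal O_E$-lattice $L\sub V_p$, put
\[
\g_L=\{\xi\in\g:\xi(L,L)\sub\mathcal O_E\}.
\]
Call $L$ \emph{large} if $[\g_L,\g_L]\sub p^2\g_L$ and $\g_LL\sub p^2L$. Replacing $L$ by $p^{-1}L$ multiplies $\g_L$ by $p^2$, so large lattices exist. For large $L$ we put
\[
K_L=\exp\g_L,\qquad \ol L=L/pL,\qquad\bg=\g_L/p\g_L.
\]
The group $K_L$ is uniform, is open in $G(\Qp)$, and acts trivially on $\ol L$. The space $\bg$ embeds in the space of biadditive maps $\ol L\times\ol L\to\mathcal O_E/p$. For a tuple $\mathbf x=(x_1,\dots,x_t)$ in $\ol L$, let
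\[
\bg^{\mathbf x}=\{\xi\in\bg:\xi(x_j,-)=\xi(-,x_j)=0\text{ for all }j\}.
\]

\begin{theo}\label{equations}
Let $L$ be large, let $K=K_L$, and let $\G\sub K$ satisfy (S) over $k$. Let $i,t\geq0$ satisfy
\begin{equation}\label{range}
i+t\leq a\qquad\text{and}\qquad
\begin{cases}t+\max(2i,1)<D&\text{if }c=1,\\ c(i+t)<D&\text{if }c\geq2.\end{cases}
\end{equation}
Then for every $\mathbf x\in\ol L^{\,t}$, the ideal $I(H_i(\G))$ contains a nonzero element of $\Sym\bg^{\mathbf x}$.
\end{theo}

\begin{proof}
We use induction on $t$, for all $V$, $L$, $\G$ and $i$ at once. If $t=0$, then \eqref{range} gives $2i<D$. It also excludes the split plane over $\Q$, which has $c=D=1$. So $H_i(\G)$ is torsion, and Lemma \ref{char}(3) applies.

Let $t\geq1$. Call a $\La$-module \emph{small} if $I(M)\cap\Sym\bg^{\mathbf x}\neq0$ for each of its finitely generated submodules $M$. The ring $\La$ is noetherian and $\Sym\bg^{\mathbf x}$ is a domain. By Lemma \ref{char}(1), small modules are therefore closed under subquotients, extensions and arbitrary direct sums. We must show that $H_i(\G)$ is small.

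\medskip

\emph{Reduction to stabilizers.} Let $\Phi$ be the set of $v\in V\cap L$ whose class in $\ol L$ is $x_1$. It is stable under $\G$, and it is dense in $V_\infty$ by weak approximation. The group $\G$ acts on $\Delta=\Delta(\Phi)$ preserving the labels $j$. So the stabilizer of a simplex spanning $U$ is $\G_U$, and it fixes that simplex pointwise.

We have $i\leq a-t\leq a-1$. By Theorem \ref{conn}, the cone of the augmentation $C_*(\Delta)\to\Z$ has no homology in degrees $\leq a-1$. Hence the map from equivariant homology
\[
H_i^\G(\Delta,\La)\longrightarrow H_i(\G,\La)
\]
is surjective. The skeleton filtration gives a spectral sequence of $\La$-modules
\[
E^1_{m-1,q}=\bigoplus_\sigma H_q(\G_{U_\sigma},\La)\ \Rightarrow\ H^\G_{m-1+q}(\Delta,\La).
\]
Here $\sigma$ runs over representatives for the $\G$-orbits of simplices with $m$ vertices, and $U_\sigma$ is the span of $\sigma$. It therefore suffices to show that $H_{i-m+1}(\G_U,\La)$ is small whenever $U$ is spanned by a simplex with $m$ vertices, $1\leq m\leq i+1$.

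\medskip

\emph{The inductive step.} Put $V'=U^\perp$ and $i'=i-m+1$. By \eqref{inv}, the triple $(V',i',t-1)$ satisfies \eqref{range}. Indeed $i'+(t-1)=i+t-m$, which deals with the first condition and with the case $c\geq2$. For $c=1$ we need
\[
t+\max(2i-m+1,\ m)<D,
\]
and both entries of this maximum are at most $\max(2i,1)$.

Let $\pi\colon V_p\to V'_p$ be the orthogonal projection, and put $L'=\pi(L)$. The Lie algebra $\g'$ of $G_{V'}(\Qp)$ consists of the $\xi\in\g$ which kill $U$. Such $\xi$ commute with $\pi$ and satisfy
\begin{equation}\label{proj}
\xi(x,y)=\xi(\pi x,\pi y).
\end{equation}
It follows that $\g'_{L'}=\g'\cap\g_L$, that $L'$ is large, and that $K_{L'}=K\cap G_{V'}(\Qp)$. In particular $\G_U\sub K_{L'}$, and $\bg'=\g'_{L'}/p$ is a subspace of $\bg$.

Put $\mathbf x'=(\pi x_2,\dots,\pi x_t)$. The class $x_1$ is represented by a vector of $U\cap L$, so $\pi x_1=0$ in $L'/pL'$. By \eqref{proj}, we obtain $(\bg')^{\mathbf x'}\sub\bg^{\mathbf x}$. Put $\La'=k[[K_{L'}]]$. By induction, $I(H_{i'}(\G_U,\La'))$ contains a nonzero element of $\Sym(\bg')^{\mathbf x'}$. By flatness,
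\[
H_{i'}(\G_U,\La)=\La\otimes_{\La'}H_{i'}(\G_U,\La').
\]
This module is small by Lemma \ref{char}(4).
\end{proof}

\subsection{From equations to codimension}

Let $\kappa$ be an algebraically closed field of characteristic $p$. A subscript $\kappa$ denotes extension of scalars. Elements of $\bg_\kappa$ are biadditive maps from $\ol L\times\ol L$ to the Artinian ring $A=\mathcal O_E\otimes_{\Zp}\kappa$. The next lemma needs some care because $x$ ranges over a finite set, which rules out a general position argument.

\begin{lemm}\label{onevector}
If $T\sub\bg_\kappa$ is a subspace of dimension at most $e+1$, then $T\cap\bg_\kappa^{x}=0$ for some $x\in\ol L$.
\end{lemm}

\begin{proof}
We use two elementary facts.
\begin{itemize}
\item[(F1)] A nonzero homogeneous polynomial of degree $d$ over $\kappa$ vanishes on at most a proportion $d/Q$ of $\F_Q^s$. If $d\leq Q$, it does not vanish on all of $\F_Q^s$.
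\item[(F2)] Let $\xi,\eta$ be linearly independent matrices such that $\xi x$ and $\eta x$ are dependent for all $x\in\kappa^s$. Then $\xi$ and $\eta$ have the same one-dimensional image. (If $\xi$ had rank $\geq2$, comparing generic $x$, $y$ and $x+y$ would show that $\eta$ is a multiple of $\xi$.)
\end{itemize}

Choose a composition series of $A$ by ideals, and filter $T$ according to the ideal in which a form takes its values. Each graded piece $T'$ is a space of $\kappa$-valued forms on $\ol L$. These forms are sesquilinear with respect to a ring homomorphism $\mathcal O_E\to\kappa$, whose image is a finite field $\F_Q$. So they factor through $L\otimes_{\mathcal O_E}\F_Q\cong\F_Q^s$, and we can write them as $\ol x^{\mathsf T}\xi y$ with $\xi\in M_s(\kappa)$. If $e=1$, then $\ol x=x$ and $\xi$ is alternating. If $e=2$, then $Q=q^2\geq4$ and $\ol x$ is the coordinatewise $q$-th power of $x$.

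Call $x$ \emph{bad} for $T'$ if $\xi x=0$ and $\ol x^{\mathsf T}\xi=0$ for some nonzero $\xi\in T'$. It suffices to find $x\in\ol L$ which is bad for no graded piece.

If $\dim T'=1$, the proportion of bad $x$ is at most $1/4$. For $e=1$ this holds because a nonzero alternating matrix has rank at least two. For $e=2$ it holds because $Q\geq4$.

If $\dim T'\geq2$, consider the $2\times2$ minors of the map $T'\to\kappa^s$, $\xi\mapsto\xi x$. They are quadratic forms in $x$. If they all vanish identically, then by (F2) all elements of $T'$ have image in a single line $\kappa w$. This forces $e=2$. A bad $x$ then satisfies $\ol x^{\mathsf T}w=0$, so the bad proportion is at most $1/4$. If some minor is nonzero and $\dim T'=2$, every bad $x$ is a zero of that minor. By (F1), the bad proportion is less than $1$ when $e=1$, and at most $1/2$ when $e=2$.

Adding these proportions proves the lemma, except when $e=2$ and there is a single piece $T'$, of dimension $3$, with a nonzero minor. In that case identify $T'$ with $\kappa^3$. Choose two rows $u(x),v(x)\in\kappa^3$ of the map $\xi\mapsto\xi x$ whose cross product
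\[
\xi_x=u(x)\times v(x)=\sum_{j\leq l}x_jx_l\,\xi_{jl}\in T'
\]
is not identically zero. When $\xi_x\neq0$, it spans the common kernel of $u(x)$ and $v(x)$. So a bad $x$ satisfies $\ol x^{\mathsf T}\xi_x=0$. The entries of $\ol x^{\mathsf T}\xi_x$ are homogeneous polynomials of degree $q+2\leq Q$. By (F1), it is enough to show that they are not all the zero polynomial.

Suppose that they are. If $q\geq3$, the monomials $x_r^qx_jx_l$ with $j\leq l$ are distinct, so all $\xi_{jl}$ vanish, a contradiction. If $q=2$, the monomials with $j<l$ still arise only once, so $\xi_{jl}=0$ for $j<l$. As the characteristic is $2$, this means that
\[
u(x)\times v(y)+u(y)\times v(x)=0\qquad(x,y\in\kappa^s).
\]
Fix $y$ with $\xi_y\neq0$. Taking the scalar product with $u(y)$ and with $v(y)$ shows that $u(x)$ and $v(x)$ always lie in the span of $u(y)$ and $v(y)$. Hence $\xi_x=f(x)\xi_y$ for a nonzero quadratic form $f$. But then $\ol x^{\mathsf T}\xi_x=f(x)\,\ol x^{\mathsf T}\xi_y$ is not identically zero, again a contradiction.
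\end{proof}

\begin{lemm}\label{linear}
Let $T\sub\bg_\kappa$ be a subspace with $T\cap\bg_\kappa^{\mathbf x}\neq0$ for every $\mathbf x\in\ol L^{\,t}$. Then $\dim T\geq\beta(t)$.
\end{lemm}

\begin{proof}
Applying Lemma \ref{onevector} to a subspace of $T$ of dimension $\min(\dim T,e+1)$, we find $x_1$ with
\[
\dim(T\cap\bg_\kappa^{x_1})\leq\max(\dim T-e-1,0).
\]
Doing this $t$ times shows that $\dim T\geq(e+1)t+1$.

For the quadratic bound, choose $x_1,\dots,x_{t+2}\in\ol L$ uniformly and independently at random. For each pair $j<l$, select a nonzero $\xi_{jl}\in T$ which kills the other $t$ vectors on both sides, the choice depending only on those $t$ vectors. Since $\xi_{jl}$ is a nonzero biadditive map,
\[
\mathrm{Prob}\big(\xi_{jl}(x_j,x_l)\neq0\big)\geq(1-1/p)^2.
\]
So for some outcome, $\xi_{jl}(x_j,x_l)\neq0$ for at least $(1-1/p)^2\binom{t+2}2$ pairs. On the other hand, $\xi_{jl}(x_{j'},x_{l'})=0$ for every other pair $j'<l'$. The corresponding $\xi_{jl}$ are therefore linearly independent.
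\end{proof}

\begin{theo}\label{codim}
Suppose that $\G$ satisfies (S) over $k$, and that $i,t\geq0$ satisfy \eqref{range}. Then $\cd H_i(\G)\geq\beta(t)$.
\end{theo}

\begin{proof}
By \S\ref{comp} we may assume that $K=K_L$ for a large $L$. By Lemma \ref{char}(2), it is enough to bound the height $h$ of a prime $\mathfrak p$ of $R=\Sym\bg$ containing $I(H_i(\G))$. Let $\kappa$ be an algebraic closure of the fraction field of $R/\mathfrak p$. Let $T\sub\Omega^1_{R/\Fp}\otimes_R\kappa=\bg_\kappa$ be spanned by the $df$ with $f\in\mathfrak p$. The ideal $\mathfrak pR_{\mathfrak p}$ has $h$ generators, so $\dim T\leq h$.

Given $\mathbf x\in\ol L^{\,t}$, Theorem \ref{equations} provides a nonzero $f\in\mathfrak p\cap\Sym\bg^{\mathbf x}$. Choose one of least degree. It is not constant, and it is not a $p$-th power because $\mathfrak p$ is prime. So one of its partial derivatives is nonzero. By minimality, that derivative is not in $\mathfrak p$. Thus $df$ is a nonzero element of $T\cap\bg_\kappa^{\mathbf x}$, and Lemma \ref{linear} gives $h\geq\beta(t)$.
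\end{proof}

\section{The Calegari--Emerton conjectures}\label{sec:main}

\subsection{Results in arbitrary signature}

\begin{proof}[Proof of Theorem \ref{bounds}]
We show that $\cd H_i(\G)\geq\beta(t)$ for every $\G$ satisfying (S) over $k$. By Theorem \ref{codim}, it suffices to check \eqref{range}.

Suppose that $\sum b_\tau=1$ and $e=1$. Then $(a,c,D)=(n,1,n)$, and $t=n-2i-1$ satisfies \eqref{range} when $i\geq1$. For $i=0$ we argue directly. The closure of $\G$ in $G(\Qp)$ is open, by strong approximation for the simply connected cover. So $\cd H_0(\G)=\dim G\geq\binom{n+1}2\geq\beta(n-1)$.

Suppose that $\sum b_\tau=1$ and $e=2$. Then $n$ is odd, $(a,c,D)=(\frac{n-1}2,2,n)$, and $i+t=a$. So \eqref{range} holds.

Suppose that $\sum b_\tau\geq2$. Then $c\geq2$, $i+t=a-1$, and $D\geq ca$. So \eqref{range} holds again.

Proposition \ref{S} now gives (1), and also (3) over $\Fp$. The module $\tH_i/p$ embeds in mod $p$ completed homology. The codimension of $\tH_i$ over $\Zp[[K]]$ is at least that of $\tH_i/p$ over $\Fp[[K]]$. This gives (3) over $\Zp$.

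For (2), we have $\cd H_s(\G)\geq a-s$ for $s<a$. By \eqref{pd}, $H_j^{BM}(\G)=0$ for $j>D-a$, and we dualize.
\end{proof}

\subsection{Results for hyperbolic spaces}

Let $G$ be as in Theorem \ref{main}. It is isogenous to the restriction of scalars of an absolutely simple group of type $B$ or $D$ over a totally real field, where we count $A_3$ as $D_3$. Outside the triality case, such a group is defined by a quadratic form or by a skew-Hermitian form over a quaternion division algebra \cite{tits}. The quaternion algebra splits at every real place, since $\SO^*(n+1)$ is neither compact nor locally isomorphic to $\SO(n,1)$ for odd $n\geq5$.

Thus $G$ is isogenous to some $G_V$. For suitable signs, we have $\sum b_\tau=1$ in case (a). In case (b) we have $e=1$, $\sum b_\tau=2$ and $a=n$.

We first treat the boundary.

\begin{lemm}\label{boundary}
For $k=\Fp$ or $\Qp$, the map $H_i(\G)\to H_i^{BM}(\G)$ is bijective for $i\geq2$ and surjective for $i=0$. For $i=1$ it is injective, with cokernel of codimension at least $D-1$.
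\end{lemm}

\begin{proof}
The boundary is empty unless $V$ is isotropic. If $V$ is isotropic, every $V_\tau$ has Witt index at least $e$. So $e=1$, and $F=\Q$ in case (a), while $F$ is quadratic in case (b). The $\Q$-rank is then one. Each boundary component is a classifying space for the intersection $\G_P$ of $\G$ with a proper parabolic subgroup. Let $N$ be the unipotent radical of that parabolic, which is abelian. In case (a), $\G_P=\G_N\cong\Z^{n-1}$. In case (b), $\G_N\cong\Z^{2n-2}$ and $\G_P/\G_N\cong\Z$.

Let bars denote closures in $K$. We have $\ol\G_N=\G_N\otimes\Zp$. By the Koszul complex and flatness, $H_*(\G_N,k[[\ol\G_P]])$ equals $k[[\ol\G_P/\ol\G_N]]$, placed in degree zero. In case (b) the group $\ol\G_P/\ol\G_N$ is procyclic, pro-$p$ and infinite, so it is isomorphic to $\Zp$. In both cases we conclude that $H_*(\G_P,k[[\ol\G_P]])=k$ in degree zero, and that $\dim\ol\G_P=D-1$.

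Inducing to $K$, we see that the homology of the boundary is concentrated in degree zero, where it has codimension $D-1$. The long exact sequence of the pair gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=\Qp$, and write $H_s^?=H_s^?(\G)$. For $K$ small, the maps to the adjoint group identify $K$ with an open subgroup of $G_V(\Qp)$. They identify some subgroup $\G'\sub\G$ of finite index with an arithmetic subgroup of $G_V$. By transfer, $H_s(\G)$ is a direct summand of $H_s(\G')$. So the bounds obtained in the proof of Theorem \ref{bounds} hold for $\G$.

Let $s<q_0$. In case (a) we have $n-2s\geq2$. The bound for $\cd H_s$ is $2(n-2s)-1$ if $e=1$, and $(3(n-2s)-1)/2$ if $e=2$. Both exceed $n-2s$. In case (b) we have $q_0=a=n$. Using Lemma \ref{boundary}, we obtain, for both values of $?$ and all $s<q_0$,
\begin{equation}\label{low}
\cd H_s^?>D-2s\quad\text{in case (a)},\qquad
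\cd H_s^?\geq2(q_0-s)-1\quad\text{in case (b)}.
\end{equation}
Since $D=2q_0+l_0$, this proves part (3) of the conjecture, with the strictness claimed.

We have $l_0\leq1$ and $q_0\geq2$. By Theorem \ref{l2} and Lemma \ref{boundary}, $H_{q_0}=H_{q_0}^{BM}$ has codimension at least $l_0$. Together with \eqref{low}, this shows that $\Ext^r_\La(H_s^?,\La)=0$ whenever $r+s<q_0+l_0$. By \eqref{pd}, $H_j^?=0$ for $j>q_0$. This proves (2), and (1) follows by duality.

If $l_0=0$, then (4) is Theorem \ref{l2}. Let $l_0=1$, so that we are in case (a). Let $m\leq q_0$ be the largest degree in which $H_m$ or $H_m^{BM}$ is nonzero; it exists because $H_0\neq0$. By \eqref{pd}, there are $s\leq m$ and a value of $?$ with $\Ext_\La^{D-m-s}(H_s^?,\La)\neq0$. Hence
\[
\cd H_s^?\leq D-m-s\leq D-2s.
\]
By \eqref{low} we must have $s=q_0$. So $\cd H_{q_0}\leq D-2q_0=l_0$, which proves (4).
\end{proof}

As Pan \cite{pan} showed for Hilbert modular varieties, good codimension bounds lead to a density statement.

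\begin{coro}
In case (a), let $n$ be even and let $K$ be small. Then the $K$-algebraic vectors are dense in $\tH^{q_0}[1/p]$.
\end{coro}

\begin{proof}
Strictness gives $\Ext^j_\La(H^{BM}_{q_0-j},\La)=0$ for $j\geq1$. By \eqref{pd}, $H_{q_0}$ embeds in $\Hom_\La(H_{q_0}^{BM},\La)$, and hence in a free module of finite rank. By the duality of \cite{st}, $\tH^{q_0}[1/p]$ is a quotient of a finite sum of copies of $C(K,\Qp)$. The regular functions on $G_{\Qp}$ are dense in $C(K,\Qp)$.
\end{proof}

\subsection{Integral coefficients}

By \cite[Theorem 1.2 ff.]{blls}, condition (S) over $\Fp$ is a statement about growth. It says that the mod $p$ Betti numbers of each $\G_U$, below the middle degree, are sublinear in the index along the $p$-congruence tower.

\begin{theo}\label{integral}
Let $G=G_V$ be as in Theorem \ref{main}. Suppose that its congruence subgroups satisfy (S) over $\Fp$. Then Conjecture \ref{conj} holds for $G$ without inverting $p$. Conversely, this hypothesis follows from Conjecture \ref{conj}(1) for the semisimple groups $G_{U^\perp}$, with $U$ positive.
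\end{theo}

\begin{proof}
Under the hypothesis, \eqref{low} holds for $k=\Fp$ by the same proof, and no transfer is needed. The inequality $\cd H_{q_0}\geq l_0$ is trivial if $l_0=0$ and is part of (S) if $l_0=1$. So \eqref{pd} gives $H_j^?=0$ for $j>q_0$ over $\Fp$. This implies (1)--(3) over $\Zp$ by \cite[Propositions 3.4 and 3.17]{hj}. The codimension of $\tH_{q_0}^?$ is at most its rational codimension $l_0$. It is positive if $l_0=1$, because the rank is then zero. This gives (4).

Conversely, (1) for $G_{U^\perp}$ implies that $H_j^{BM}(\G_U)=0$ over $\Fp$ for $2j>D(U^\perp)$, by \cite[Proposition 3.4]{hj}. Condition (S) follows as in Proposition \ref{S}.
\end{proof}

\begin{rema}
We indicate where the method stops.
\begin{enumerate}
\item We cannot verify (S) over $\Fp$ for these groups. The $\Fp$-$L^2$-Betti numbers of hyperbolic manifolds are the subject of \cite{singer}, but we know no approximation theorem identifying them with the growth rates in a congruence tower.
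\item For $\HH^n\times\HH^n$ with $n$ odd we have $l_0=2$, and Theorem \ref{l2} only gives codimension at least one in degree $q_0$.
\item The frame complex controls degrees below $a$. When $c\geq3$ and $a$ is large, this does not reach the middle degree. Triality groups have no vector representation over $F$ or $B$ from which to build the complex.
\end{enumerate}
\end{rema}

\section{Complexes of positive frames}\label{sec:frames}

In this section $\ol H_*$ denotes reduced integral homology. The empty simplex sits in degree $-1$.

\subsection{A lemma on convex sets}

Let $Y$ be a finite-dimensional real vector space, and let $C\sub Y^m$ be nonempty. Let $\mathcal N(C)$ be the simplicial complex whose simplices are the partial tuples $(y_j)_{j\in J}$, $J\sub\{1,\dots,m\}$, which extend to a point of $C$.

\begin{lemm}\label{convex}
If $C$ is open and convex, then $\ol H_q(\mathcal N(C))=0$ for $q\leq m-2$.
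\end{lemm}

\begin{proof}
For a partial tuple $\rho$, possibly empty, let $A_\rho\sub Y^m$ be the affine subspace of its extensions. For an open set $O\sub Y^m$, form the double complex
\[
\bigoplus_\rho C_*^{\mathrm{sing}}(A_\rho\cap O).
\]
Here $\rho$ has horizontal degree $|\rho|-1$. The horizontal differential is the alternating sum of the inclusions obtained by deleting one entry of $\rho$. Let $h_q(O)$ be the homology of the total complex.

The functor $h_*$ commutes with directed unions. It has Mayer--Vietoris sequences, by the theorem on small simplices applied in each column. Also $h_*(\emptyset)=0$. If $O$ is nonempty and convex, each $A_\rho\cap O$ is empty or contractible, and so $h_q(O)=\ol H_q(\mathcal N(O))$.

Call a product of $m$ open convex subsets of $Y$ a box. For a nonempty box $O$, the complex $\mathcal N(O)$ is a join of $m$ nonempty discrete sets. Hence $h_q(O)=0$ for $q\leq m-2$. An intersection of two boxes is a box. By Mayer--Vietoris and induction on the number of boxes, the same vanishing holds for every finite union of boxes. Finally, $C$ is a directed union of such finite unions.
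\end{proof}

\subsection{The connectivity theorem}

\begin{theo}\label{conn}
If $\Phi\sub V_\infty$ is dense, then $\ol H_q(\Delta(\Phi))=0$ for $q\leq a-2$.
\end{theo}

\begin{proof}
We may assume $a\geq1$. It is enough to treat $\Phi=V_\infty$. Indeed, suppose that a cycle in $\Delta(\Phi)$ bounds in a finite subcomplex of $\Delta(V_\infty)$. Replace each vertex $(j,v)$ of that subcomplex having $v\notin\Phi$ by $(j,v')$, with $v'\in\Phi$ close to $v$. Positivity is an open condition, so this defines a simplicial map to $\Delta(\Phi)$. It fixes the cycle, which therefore bounds in $\Delta(\Phi)$.

\medskip

Choose orthogonal decompositions $V_\tau=V_\tau^+\oplus V_\tau^-$ into a positive and a negative definite part. They give $V_\infty=V_\infty^+\oplus V_\infty^-$, and we write $v=v^++v^-$. Call a family in $V_\infty^+$ \emph{free} if its components in $V_\tau^+$ are linearly independent for every $\tau$.

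Let $\Omega$ be the set of tuples $Z=(Z_\tau)$ of linear maps $Z_\tau\colon V_\tau^+\to V_\tau^-$ of operator norm less than $1$. It is open and convex. Each $Z\in\Omega$ gives a map $V_\infty^+\to V_\infty^-$. The maximal positive definite subspaces of $V_\tau$ are exactly the graphs of the maps $Z_\tau$. This yields the following criterion:
\begin{itemize}
\item[($*$)] $(v_j)$ is a positive frame if and only if $(v_j^+)$ is free and some $Z\in\Omega$ satisfies $Zv_j^+=v_j^-$ for all $j$.
\end{itemize}

Let $z$ be a reduced cycle of $\Delta(V_\infty)$ of degree $\leq a-2$. Call the finitely many vertices occurring in $z$ \emph{old}. A simplex, possibly empty, is old if all its vertices are. Choose $u_1,\dots,u_a\in V_\infty^+$ with the following two properties.
\begin{itemize}
\item For each old simplex $(v_j)_{j\in J}$, the family consisting of the $v_j^+$ for $j\in J$ and the $u_j$ for $j\notin J$ is free.
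\item For each old vertex $(j,v)$, we have $u_j\neq v^+$.
\end{itemize}
Since $ea\leq a_\tau$ for all $\tau$, these are finitely many nonempty Zariski open conditions, so such a choice exists. Call the vertices of the form $(j,u_j+y)$, with $y\in V_\infty^-$, \emph{new}. No vertex is both old and new. Let $\Delta'$ be the full subcomplex on the old and new vertices. We show that $z$ bounds in $\Delta'$.

Let $\sigma=(v_j)_{j\in J}$ be an old simplex. Put
\[
C_\sigma=\big\{(Zu_j)_{j\notin J}\ :\ Z\in\Omega,\ Zv_j^+=v_j^-\text{ for all }j\in J\big\}\sub(V_\infty^-)^{a-|J|}.
\]
This set is nonempty by ($*$), and it is convex. It is also open. Indeed, by freeness, the map $Z\mapsto(Zu_j)_{j\notin J}$ is surjective on the affine space of all solutions of the equations $Zv_j^+=v_j^-$. By ($*$), the sets $\rho$ of new vertices for which $\sigma\cup\rho$ is a simplex form the complex $\mathcal N(C_\sigma)$.

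Filter the augmented chain complex of $\Delta'$ by the number of old vertices in a simplex. The $r$-th graded piece is a direct sum over the old simplices $\sigma$ with $r$ vertices. The summand for $\sigma$ is the augmented chain complex of $\mathcal N(C_\sigma)$, shifted up by $r$. By Lemma \ref{convex}, it has no homology in degrees $\leq(a-r-2)+r=a-2$. Therefore $\ol H_q(\Delta')=0$ for $q\leq a-2$, and $z$ is a boundary.
\end{proof}

\end{document}
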